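# Finite clusters percolate above the critical point in every dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Bernoulli bond percolation on $\mathbb Z^d$ with $d\ge3$, we prove that the complement of the infinite cluster has an infinite component when $p$ is slightly above $p_c$. This answers a question of Grimmett, Holroyd and Kozma, previously settled only for $d\ge9$. We also prove that $\mathbb Z^d$ recovers from fires, in the sense of self-destructive percolation, for all $d\ge4$; this was known for $d\ge11$. The main new estimate says that two distinct critical clusters are superpolynomially unlikely to run side by side along a long path.

## 1. Introduction

Give the edges of $\mathbb Z^d$ independent uniform labels in $[0,1]$. Let $\omega_p$ be the set of edges with label at most $p$, and let $\mathcal C_p$ be the vertex set of its infinite cluster. Grimmett, Holroyd and Kozma [GHK] defined
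$$p_{\rm fin}=\sup\{p:\ \mathbb Z^d\setminus\mathcal C_p\text{ has an infinite component a.s.}\}.$$
One has $p_{\rm fin}=p_c$ for $d=2$, and they asked whether $p_{\rm fin}>p_c$ for all $d\ge3$.

They proved this for $d\ge19$, and their proof extends to $d\ge11$ by [FH]. It needs a one-arm bound believed to fail for $d=3,4$. Bock, Damron, Newman and Sidoravicius [BDNS] reached $d\ge10$. Jiang and Lang [JL] reached $d\ge9$ by a stochastic domination argument, which they expect to fail for $d=3$. We settle the question in all dimensions.

**Theorem 1.** *Let $d\ge3$ and $h\ge0$. There is $p>p_c$ such that, almost surely, the set of vertices at distance greater than $h$ from $\mathcal C_p$ has an infinite component. In particular $p_c<p_{\rm fin}$.*

By [GHK, Theorem 1.2], it follows that $p_c<p_{\rm surf}$ for all $d\geq 3$. That is, infinite surfaces of dual plaquettes exist strictly above $p_c$. This answers the second question of [GHK].

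**Theorem 2.** *Let $d\ge4$ and $p'>p_c$. There is $p>p_c$ such that $\omega_{p'}$ almost surely contains an infinite path avoiding $\mathcal C_p$.*

Ahlberg, Duminil-Copin, Kozma and Sidoravicius [ADKS] proved this in high dimensions ($d\ge11$, using [FH]). As they explain, it implies that $\mathbb Z^d$ *recovers from fires*: after a sufficiently thin infinite cluster is removed, an arbitrarily small sprinkling restores percolation. Theorem 2 remains open for $d=3$.

Distances are measured in the $\ell^\infty$ norm. We write $\Lambda_n(x)$ and $S_n(x)$ for the ball and sphere of radius $n$ about $x$, omitting $x$ when $x=0$. A *$*$-path* is a sequence of distinct vertices in which consecutive vertices are at distance 1. A *cluster in $W$* is a cluster of the configuration restricted to $W$. Both theorems rest on the following estimate.

**Theorem 3.** *Let $d\ge2$, $p=p_c$, and let $r,K\ge1$ be integers. There is $C$ such that, for every box $V=\Lambda_n$ and every $\ell\ge1$, the following event has probability at most $C|V|\ell^{-K}$: there are two distinct clusters in $V$, and a $*$-path in $V$ of diameter at least $\ell$, every vertex of which is within distance $r$ of both clusters.*

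### Outline

Lowering $p$ slightly below $p_c$ cuts $\mathcal C_p$ into small pieces. Using Theorem 3, we show that the places where different pieces meet do not percolate. A neighbourhood of $\mathcal C_p$ is therefore covered by two sets with small components. For topological reasons, two such sets cannot block all paths to infinity when $d\ge3$. This is done in Sections 7 and 8.

For Theorem 3, call two sets running side by side a *seam*. We mark a smallest set of vertices meeting the sides of all seams of a given size. Local modifications turn certain points of longer seams into branch points between marks. A Burton–Keane type count [BK], proved in Section 2, bounds the number of branch points by a constant times the number of marks. Sections 3–5 give three situations in which there are many possible modifications, so that this constant can be made small. Section 6 shows that every long seam is in one of the three situations.

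### Results used

**(P1)** There is almost surely no infinite cluster at $p_c$, for every $d\ge2$. Kozma and Nitzan [KN] reduced this to an inequality that was proved in 2026 [An, Op]; see the expositions [BR, Go].

**(P2)** There is $\alpha=\alpha(d)\in(0,1)$ such that, for large $n$, the probability that two distinct clusters in $\Lambda_n$ each meet both $\Lambda_{n^\alpha}$ and $S_n$ is at most $n^{-\alpha}$. This is due to Cerf [Ce]; see [DKT, Proposition 1].

**(P3)** The van den Berg–Kesten–Reimer inequality [Re]: the probability that two events depending on finitely many edges occur disjointly is at most the product of their probabilities.

**(P4)** In a finite graph, let $\partial U$ be the set of edges with exactly one endpoint in $U$. Fix a vertex set $P$ and a vertex $z\notin P$. A connected set $U\ni z$ avoiding $P$ is *$(z,P)$-important* if every strictly larger connected set avoiding $P$ has more boundary edges. There are at most $4^M$ important sets with $|\partial U|\le M$. See [Ma, CLL] and [CFK, Theorem 8.11].

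**(P5)** The Hex theorem [Ga]: if a cube in $\mathbb Z^k$ is coloured with colours $1,\dots,k$, then for some $i$ a $*$-path of colour $i$ joins the two faces orthogonal to the $i$th axis.

We also use exponential decay for $p<p_c$ and, for Theorem 2, standard supercritical coarse graining [Gr].

## 2. Counting branch points

In this section $H$ is a finite graph of maximum degree at most $\Delta$, and $M,\nu\ge1$ are integers. Constants $C$ depend only on $\Delta$ and $M$.

The case $\nu=1$ of the next lemma is a form of the anti-isolation lemma from parameterized complexity.

**Lemma 4.** *Fix a vertex $z$ and a vertex set $P$. At most $C\nu$ points of $P$ lie in some connected set $Y\ni z$ with $|\partial Y|\le M$ and $|Y\cap P|\le\nu$.*

*Proof.* First let $\nu=1$. We may assume $z\notin P$. If $v\in P$ lies in such a set $Y$, then the component of $z$ in $Y\setminus\{v\}$ avoids $P$, is adjacent to $v$, and has at most $M+\Delta$ boundary edges. A maximal connected superset that avoids $P$ and has at most $M+\Delta$ boundary edges is important and is adjacent to $v$. By (P4) there are at most $(M+\Delta)4^{M+\Delta}$ such points $v$.

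For general $\nu$, choose a set $Y_v$ for each such point $v$, and join $v$ to the other such points in $Y_v$. The resulting graph has average degree at most $2(\nu-1)$. So it has an independent set $P'$ containing at least a fraction $1/(2\nu)$ of the points. Apply the case $\nu=1$ to $P'$. ∎

The next construction is standard; compare [FM].

**Lemma 5.** *For every vertex set $P$ there is a set $\Gamma$ with $|\Gamma|\le|P|/\nu$ such that every connected set $Y$ avoiding $\Gamma$ satisfies $|Y\cap P|\le\Delta\nu(|\partial Y|+1)$.*

*Proof.* Take a rooted spanning tree of each component. Repeatedly choose a deepest vertex whose remaining subtree contains at least $\nu$ points of $P$, put it in $\Gamma$, and remove that subtree. Each removed subtree contains at most $\Delta\nu$ points of $P$, and fewer than $\nu$ points remain in each component. Every removed subtree that meets $Y$ contains an edge of $\partial Y$. ∎

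Now fix a set $\Gamma$ of vertices, called *marks*.

- A family of connected sets is *$M$-separated* if each member has at most $M$ boundary edges and any two members share at most $M$ vertices.
- A vertex $x$ is an *$M$-junction* if there is an $M$-separated triple $U_1,U_2,U_3$, each member of which contains $x$ and a mark.
- A connected set $A$ is *saturated* if $|\partial A'|>|\partial A|$ for every connected $A'\supsetneq A$ such that $A'\setminus A$ has no marks.
- An edge is *$M$-pinned* if it lies in $\partial A$ for some saturated set $A$ that contains a mark and has $|\partial A|\le M$.

**Lemma 6.** *There are at most $C|\Gamma|$ $M$-junctions and at most $C|\Gamma|$ $M$-pinned edges.*

The splitting in Step 2 below is borrowed from the construction of vertex sparsifiers [CDL].

*Proof.* **Step 1: three given marks.** Fix marks $a_1,a_2,a_3$, not necessarily distinct. We show that at most $C$ junctions admit a triple with $a_i\in U_i$ for all $i$.

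List these junctions as $x^1,x^2,\dots$, with triples $(U^k_i)_i$. Colour each pair $k<l$ by the two sets
$$I^+=\{i:x^l\in U_i^k\},\qquad I^-=\{i:x^k\in U_i^l\}.$$
Let $P$ be a monochromatic set of more than $M+1$ junctions. The bound on intersections forces $|I^+|,|I^-|\le1$, so some index $i$ lies in neither set. For each $x^k\in P$, the set $U_i^k$ contains $a_i$ and $x^k$, and no other point of $P$. Lemma 4 gives $|P|\le C$. Ramsey's theorem finishes the step.

**Step 2: splitting.** Start with the whole vertex set as a single piece. Suppose some piece can be divided into two parts, each with more than $3M$ marks, with at most $M$ edges between them. Then delete these edges, mark their endpoints, and regard the two parts as pieces. Repeat while possible.

Each split lowers the sum over pieces of (number of marks $-\,3M$) by at least $M$, and leaves this sum positive. So there are at most $|\Gamma|/M$ splits. We end with a graph $H'$ and marks $\Gamma'$, where $|\Gamma'|\le3|\Gamma|$, having deleted at most $|\Gamma|$ edges.

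Each component of $H'$ is *unbreakable*: a subset with at most $M$ boundary edges contains either at most $3M$ of its marks or all but at most $3M$.

**Step 3: passing to $H'$.** If $U$ is connected in $H$ and meets $\Gamma$, then every $H'$-component of $U$ meets $\Gamma'$. So junctions of $(H,\Gamma)$ are junctions of $(H',\Gamma')$.

Next let $A$ be saturated in $(H,\Gamma)$ and let $A_1$ be an $H'$-component of $A$. Write $f(U)=|\partial_{H'}U|$. Suppose that $Y\ne\emptyset$ avoids $A_1\cup\Gamma'$ and that $A_1\cup Y$ is connected in $H'$. Then $Y\not\subset A$, the set $A\cup Y$ is connected in $H$, and no deleted edge touches $Y$. Hence $f(A\cup Y)>f(A)$. By submodularity, and because $H'$ has no edges between $A_1$ and $A\setminus A_1$,
$$f(A_1\cup Y)\ge f(A\cup Y)-f(A)+f\big(A_1\cup(Y\cap A)\big)>f(A_1).$$
So $A_1$ is saturated in $(H',\Gamma')$, and undeleted pinned edges remain pinned.

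It therefore suffices to treat a connected unbreakable graph with $k$ marks. Call a set *small* if it has at most $3M$ marks.

**Step 4: junctions.** If $k\le7M$, apply Step 1 to all triples of marks. Otherwise at least two of $U_1,U_2,U_3$ are small, because two sets that are not small share at least $k-6M>M$ marks.

The union of the small sets is connected, has at most $3M$ boundary edges, and has at most $9M$ marks. Once one of its marks is chosen, Lemma 4 leaves at most $C$ choices for the others. A set $U_i$ that is not small contains one of $3M+1$ marks fixed in advance. So at most $Ck$ triples of marks account for all junctions, and Step 1 applies.

**Step 5: pinned edges.** Let $e\in\partial A$, with $A$ as in the definition. Suppose $A$ is not small, and let $W$ be the component of $A^c$ that $e$ enters. Then $W$ is small, and it contains a mark since $A$ is saturated. The set $W^c$ is connected. It is saturated, because adding a subset of $W$ changes $|\partial A|$ and $|\partial W^c|$ by the same amount. So we may replace $A$ by $W^c$.

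Thus we may assume that $A$ or $A^c$ is connected, small, and contains a mark. By Lemma 4 there are at most $Ck$ possibilities for $A\cap\Gamma$. For any $a\in A\cap\Gamma$, the set $A$ is $(a,\Gamma\setminus A)$-important. By (P4), each possibility accounts for at most $M4^M$ edges. ∎

## 3. Seams

In Sections 3–6 we work at $p=p_c$ in a fixed box $V$ of radius at least 1. All balls and spheres are intersected with $V$. "Connected" and $\partial$ refer to the graph of open edges, unless we say "lattice-connected". Fix $r$ and $K$, and put
$$Q_x=\Lambda_{r+1}(x),\qquad q=(2r+3)^d,\qquad J=5K+5,\qquad m=1+2dq(J+1).$$
Constants $C$ depend only on $d,r,K$.

To *fill* a set is to open all edges with both endpoints in it. A filled box $Q_x$ is 2-edge-connected.

We often use *finite energy*. If every configuration in $\mathcal E$ can be changed on a fixed set of $k$ edges into one in $\mathcal E'$, then $\mathbb P(\mathcal E)\le\min(p,1-p)^{-k}\,\mathbb P(\mathcal E')$.

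**Definition.** A *seam* consists of an $m$-separated pair $(A,B)$, called its *sides*, and a $*$-path $\gamma$ such that $\Lambda_r(x)$ meets both sides for every $x\in\gamma$. Its *size* is $1+\operatorname{diam}\gamma$. It is *simple* if $A\cap B=\emptyset$ and $|\partial A|,|\partial B|\le1$. For real $s>0$, a (*simple*) *$s$-side* is a side of a (simple) seam of size at least $s$.

Let $\tau_s$ be the least cardinality of a set meeting every $s$-side, and let $T(s)=\mathbb E\tau_s$. We will prove
$$T(\ell)\le C|V|\ell^{-K}.\tag{1}$$
Two distinct clusters form an $m$-separated pair, so (1) implies Theorem 3.

The choice of $m$ gives the following stability property.

**(S)** If we fill at most $J+1$ boxes $Q_x$, and add to each side of a simple seam those boxes that it meets, then we obtain a seam with the same path.

Let $\mathcal J_x(M,s)$ be the event that there is an $M$-separated triple, each member of which contains $x$ and an $s$-side. Let $\mathcal G_x(s)$ be the event that filling $Q_x$ produces a configuration in $\mathcal J_x(2m,s)$. Apply Lemma 6 with a smallest set meeting all $s$-sides as the marks, and then use finite energy. This gives
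$$\sum_x\mathbb P(\mathcal J_x(M,s))\le C_M\,T(s),\qquad\sum_x\mathbb P(\mathcal G_x(s))\le C\,T(s).\tag{2}$$
If $s\le1$, every singleton is an $s$-side, so $\mathcal J_x(2m,s)$ and $\mathcal G_x(s)$ always occur.

For an $m$-separated pair, let $\Sigma(A,B)$ consist of $A\cap B$ and all endpoints of edges in $\partial A\cup\partial B$. It has at most $5m$ vertices.

A *pocket* of a connected set $U$ is a connected set $X\subsetneq U$ with $|\partial X|=1$. Its boundary edge is a bridge of $U$, so $U\setminus X$ is connected. Two pockets of $U$ that both avoid some vertex of $U$ are nested or disjoint.

The first of our three situations is that three sets meet in many places. An *$s$-triple* is an $(m+1)$-separated triple, each member of which contains a simple $s$-side. We drop the last requirement when $s\le1$. A *contact* of the triple is a vertex $x$ such that $Q_x$ meets all three members.

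**Lemma 7.** *Let $\mathcal T(n,s)$ be the set of all contacts of those $s$-triples that have at least $n$ contacts. Then $\mathbb E|\mathcal T(n,s)|\le Cn^{-J}T(s)$.*

*Proof.* At least $n^J|\mathcal T(n,s)|$ sequences $(x_0,\dots,x_J)$ consist of contacts of a common $s$-triple. Given such a sequence, fill its boxes and add them to all three members. The new triple is $2m$-separated.

By (S), the new configuration lies in $\mathcal J_{x_0}(2m,s)$. Moreover each $x_i$ is a $2m$-junction for the single mark $x_0$. By Lemma 6, any configuration has at most $C$ such junctions for a given $x_0$. Finite energy therefore bounds the expected number of sequences by $C\sum_{x_0}\mathbb P(\mathcal J_{x_0}(2m,s))$. Now use (2). ∎

## 4. Combs

In the second situation, $A$ comes close to many places that are doubly connected in $B$.

Let $(A,B)$ be an $m$-separated pair in a configuration $\omega$. Let $R\subset B$ satisfy $|R|\le5m+101$, and let $F$ be a set of $n$ vertices. Assume the following.

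**(C1)** The boxes $Q_x$, $x\in F$, are pairwise disjoint, avoid $\Sigma(A,B)\cup R$, and all meet $A$.

**(C2)** Each of these boxes is joined to $R$ by two edge-disjoint open paths in $B$.

A *$j$-descendant* is a configuration obtained from $\omega$ as follows. Choose at most $j$ of the boxes, with union $O$, and fill each of them. Then close some edges that have both endpoints in $A$ and leave a chosen box, in such a way that $A\cup O$ remains connected. By (C1), no edge with both endpoints in $B$ gets closed.

We call $(A,B,R,F)$ an *$(n,s)$-comb* if, in addition:

**(C3)** Every $J$-descendant lies in $\mathcal G_x(s)$ for all but at most $2qJ$ vertices $x\in F$.

**Lemma 8.** *There is a constant $n_*$ such that, for all $n\ge n_*$ and $s>0$, some random set $\mathcal F(n,s)$ meets $F$ for every $(n,s)$-comb and satisfies $\mathbb E|\mathcal F(n,s)|\le Cn^{-J}T(s)$.*

*Proof.* Let $\lambda$ be an integer constant chosen below. Put $n_J=\lfloor(n-1)/\lambda^J\rfloor$ and $n_j=\lambda^{J-j}n_J$, so that $n_0<n$. Take $n_*$ large enough that $n_J\ge2qJ$.

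By downward induction on $j$, we assign to every configuration $\eta$ a set $\mathcal F_j(\eta)$ such that:

- $\mathbb E|\mathcal F_j|\le Cn^{j-J}T(s)$;
- $|F\setminus\mathcal F_j(\eta)|\le n_j$ whenever $\eta$ is a $j$-descendant of an $(n,s)$-comb $(A,B,R,F)$ in any configuration.

Then $\mathcal F_0$ is the required set. By (2) and (C3), we can start with $\mathcal F_J(\eta)=\{x:\eta\in\mathcal G_x(s)\}$.

**Definition of $\mathcal F_j$.** Suppose $\mathcal F_{j+1}$ is defined, and put $\nu=n_{j+1}$. For each configuration $H$, let $\Gamma(H)$ be the set given by Lemma 5 for the union of the boxes $Q_x$ with $x\in\mathcal F_{j+1}(H)$.

Put $x$ in $\mathcal F_j(\eta)$ if $\eta$ can be changed on the edges touching $Q_x$ into a configuration $H$ in which some edge touching $Q_x$ is $2m$-pinned for the marks $\Gamma(H)$. By finite energy and Lemma 6,
$$\mathbb E|\mathcal F_j|\le C\,\mathbb E|\Gamma|\le C\nu^{-1}\mathbb E|\mathcal F_{j+1}|.$$
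This proves the first property.

**Generic vertices.** Let $\eta$ be a $j$-descendant of a comb, and let $O$ be the union of its chosen boxes. Put
$$P=\bigcup_{x\in F}Q_x,\qquad\Sigma'=\Sigma(A,B)\cup R\cup O,\qquad c=2d(4m+1)+q.$$
By Lemma 5 and the induction hypothesis, in every $(j+1)$-descendant $H$,
$$Y\text{ connected},\quad|\partial Y|\le4m,\quad Y\cap\Gamma(H)=\emptyset\quad\Longrightarrow\quad|Y\cap P|\le c\nu.\tag{3}$$

Call $x\in F$ *generic* if the following hold in $\eta$.

**(G1)** No connected set with at most $5m$ boundary edges and at most $(c+q)\nu$ points of $P$ meets both $Q_x$ and $\Sigma'$.

**(G2)** $Q_x$ meets a component of $A\setminus O$ that contains more than $q+2dqc\nu$ points of $P$.

Since $|\Sigma'|\le C$, Lemma 4 shows that (G1) fails for at most $C\nu$ vertices. Since $A\cup O$ is connected, $A\setminus O$ has at most $m$ components, so (G2) also fails for at most $C\nu$ vertices. We can therefore fix the constant $\lambda$ so that at most $\lambda\nu=n_j$ vertices are not generic. It remains to show that every generic $x$ lies in $\mathcal F_j(\eta)$.

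**The modification.** Removing $Q_x$ from the component in (G2) leaves at most $2dq$ components, each joined to $Q_x$ by an open edge. One of them, $A'$, has more than $c\nu$ points of $P$. By (C1), all open edges between $A'$ and $Q_x$ have both endpoints in $A$.

Fill $Q_x$ and close all of these edges except one, $e$. Let $z$ be the endpoint of $e$ in $Q_x$, so that $z\in A\setminus B$. The resulting configuration $H$ is a $(j+1)$-descendant. In $H$ we have $|\partial A'|\le2m$, and every edge of $\partial A'$ other than $e$ has its outer endpoint in $\Sigma'$. By (3), $A'$ contains a mark.

**The edge $e$ is pinned.** Consider the connected sets obtained from $A'$ by adding unmarked vertices. Among those with the fewest boundary edges, let $A^*$ be maximal. It is saturated and $|\partial A^*|\le2m$, so it suffices to show that $z\notin A^*$.

Suppose $z\in A^*$, and let $Y$ be the component of $z$ in $A^*\setminus A'$. The set $A^*\setminus Y$ is connected, so it has at least as many boundary edges as $A^*$. Hence at least half of the edges of $\partial Y$ lead to $A'$. In particular $|\partial Y|\le4m$, and (3) gives $|Y\cap P|\le c\nu$.

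Every $\eta$-component of $Y\cup Q_x$ meets $Q_x$, has at most $5m$ boundary edges in $\eta$, and has at most $(c+q)\nu$ points of $P$. By (G1), $Y$ avoids $\Sigma'$. So $e$ is the only open edge from $Y$ to $A'$, and $\partial Y$ contains at most one other edge.

As $Q_x$ is 2-edge-connected, it follows that $Q_x\subset Y$. The two paths in (C2) are open in $H$. They do not use $e$, and both must leave $Y$ to reach $R$. This is a contradiction. ∎

## 5. Anchors

In the third situation, a seam passes close to a pocket and then continues for a long distance.

Call $x$ a *$(\rho,s)$-anchor* if there are an $m$-separated pair $(A,B)$, disjoint pockets $X_1,X_2$ of $A$, disjoint pockets $Z_1,Z_2$ of $B$, and a $*$-path $x,y_1,\dots,y_u$ with the following properties. Here $\Phi=X_1\cup X_2\cup Z_1\cup Z_2$.

**(A1)** $\Sigma(A,B)$ avoids $\Lambda_\rho(x)\cup\Phi$.

**(A2)** For $j=1,2$, the sets $X_j,Z_j$ are the sides of a simple seam of size at least $s$.

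**(A3)** $Q_x$ meets $Z_1$, and $y_u\notin\Lambda_\rho(x)$.

**(A4)** For each $t$, the ball $\Lambda_r(y_t)$ meets both $A$ and $B$, and $Q_{y_t}$ avoids $\Phi$.

**Lemma 9.** *For every $\varepsilon>0$ there is $\rho$, independent of $V$ and $s$, such that the expected number of $(\rho,s)$-anchors is at most $\varepsilon T(s)$.*

*Proof.* We will choose a large even integer $N$, and then radii $\rho_0=r+2,\rho_1,\dots,\rho_{N+2}$ with $\rho_{i+1}\ge\rho_i+2r+2$. Put $\rho=\rho_{N+2}+r$. Write $D_i=\Lambda_{\rho_i}(x)$ and $S^i=S_{\rho_i}(x)$.

For each anchor $x$, fix data as in the definition. Choose $a_t\in A\cap\Lambda_r(y_t)$, and put $w=a_1\in Q_x$. The set $A^\circ=A\setminus(X_1\cup X_2)$ is connected, avoids $\Phi$, contains every $a_t$, and meets every $S^i$.

Call the outer endpoints of $\partial X_1$ and $\partial X_2$ *attachment points*. They lie in $A^\circ$. Let $\Omega_i$ be the lattice-connected component of $w$ in $D_i\setminus\Phi$.

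**Step 1: discarding extra arms.** For $0\le i\le N+1$, say that the anchor has an *extra arm at level $i$* if $A^\circ$ contains two edge-disjoint open paths:

- a path, possibly of length zero, from $\Omega_i$ to an attachment point;
- a path $\pi$ from $D_i$ to $S^{i+1}$.

We may shorten $\pi$ so that it lies in $D_{i+1}$ and has no edge inside $D_i$.

In this case fill $Q_x$ and $\Omega_i$, and put $O=Q_x\cup\Omega_i$. Give the edges of $\pi$ arbitrary states. Consider
$$U_1=Z_1\cup Q_x,\qquad U_2=(B\setminus Z_1)\cup O,\qquad U_3=\text{the component of $x$ in }A\cup O.$$
These sets contain $x$ and form an $M_i$-separated triple, where $M_i=2m+2d(2\rho_i+1)^d$. They contain, respectively, $Z_1$, $Z_2$, and one of $X_1,X_2$. Filling $\Omega_i$ and changing $\pi$ affect no edge touching $\Phi$. So, as in (S), each $U_j$ contains an $s$-side.

Thus, after a change inside $D_i$, the events $\mathcal J_x(M_i,s)$ and $\{D_i\leftrightarrow S^{i+1}\}$ occur disjointly. By finite energy, (P3) and (2), the expected number of anchors with an extra arm at level $i$ is at most
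$$C(\rho_i)\,\mathbb P_{p_c}(\Lambda_{\rho_i}\leftrightarrow S_{\rho_{i+1}}\text{ in }\mathbb Z^d)\,T(s).$$
Given $N$, (P1) lets us choose the radii successively so that these terms sum to at most $\varepsilon T(s)/2$.

**Step 2: without extra arms, there are many boxes to fill.** Put $D=D_{N+1}$, $D'=D_N$ and $S=S^{N+1}$. For any configuration and any $w\in Q_x$, let $\mathcal K$ and $\mathcal K'$ be the clusters of $w$ in $D$ and in $D'$. Call $(w,y)$ *admissible* if:

- **(a)** $Q_y\subset D'$, and $Q_y$ meets $\mathcal K'$;
- **(b)** $\mathcal K$ meets $S$ and has a bridge separating $w$ from $S$, both sides of which meet $Q_y$;
- **(c)** there are no two edge-disjoint open paths in $D$ from $\mathcal K'$ to $S$;
- **(d)** some cluster in $D$ other than $\mathcal K$ meets both $Q_y$ and $S$.

We claim that, for an anchor with no extra arm, at least $N/2$ of the pairs $(w,y_t)$ are admissible.

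First, $\Omega_{N+1}$ contains no attachment point, since otherwise there is an extra arm at level $N+1$. With (A1), this gives $\mathcal K\subset A^\circ$ and $\mathcal K'\subset\Omega_N$.

Next let $i\le N$. Some edge $g_i$ separates $\Omega_i\cap A^\circ$ from $S^{i+1}$ in $A^\circ$. To see this, regard the attachment points as one sink of capacity 1 and $S^{i+1}$ as another. If no such edge existed, Menger's theorem would give edge-disjoint paths from $\Omega_i$ to both sinks, which is an extra arm.

Let $E_i$ be the component of $w$ in $A^\circ-g_i$. Then
$$\Omega_i\cap A^\circ\subset E_i\subset D_{i+1}\setminus S^{i+1},$$
so $E_i\subset\mathcal K$. The edge $g_N$ gives (c).

For even $i\le N-2$, let $t_i$ be the first $t$ with $a_{t+1}\notin E_i$. The boxes $Q_{y_t}$ with $t\le t_i$ lie in $D_{i+2}$ and avoid $\Phi$. Their union is lattice-connected and contains $w$, so it lies in $\Omega_{i+2}$. Hence $a_1,\dots,a_{t_i+1}\in E_{i+2}$. In particular the times $t_i$ are distinct.

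Put $y=y_{t_i}$. The box $Q_y$ contains $a_{t_i}\in E_i\subset\mathcal K'$ and $a_{t_i+1}\in\mathcal K\setminus E_i$. This gives (a) and (b). The set $B$ is connected, meets $Q_y$, leaves $D$, and avoids $A\cap D$. This gives (d) and proves the claim.

Moreover, filling any one $Q_{y_t}$ produces a configuration in $\mathcal G_x(s)$. Indeed, after $Q_x$ is filled too, use (S) and the triple from Step 1 with $O=Q_x\cup Q_{y_t}$.

**Step 3: the filled box can be recovered.** Fix $w$ and a configuration $H$. Call $y$ a *candidate* if $H$ is obtained by filling $Q_y$ in some configuration $\omega_y$ for which $(w,y)$ is admissible. Write $\mathcal K_y,\mathcal K'_y$ for the clusters of $w$ in $\omega_y$. We show that no three candidates have pairwise disjoint boxes.

Let $y,y'$ be candidates with disjoint boxes. We first show that
$$Q_{y'}\subset\mathcal K_y.\tag{4}$$
Suppose not. As $Q_{y'}$ is filled in $\omega_y$, it is disjoint from $\mathcal K_y$. So the open edges of $\mathcal K_y$ and all edges of $Q_y$ are open in $\omega_{y'}$. The bridge $g'$ given by (b) for $y'$ therefore lies on a path from $w$ to $S$ inside $\mathcal K_y$.

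The filled box $Q_y$ lies on one side of $g'$ in $\mathcal K_{y'}$. The other side avoids $Q_y$, so it is connected in $\omega_y$. It contains an endpoint of $g'$, so it lies in $\mathcal K_y$. But it meets $Q_{y'}$ by (b). This contradiction proves (4).

Now let $y,y',y''$ be candidates with pairwise disjoint boxes. By (a), all three boxes are connected to $w$ in $H$ restricted to $D'$. Label them so that $Q_y$ is farthest from $w$ in this graph. Shortest paths from $w$ to the other two boxes avoid $Q_y$. Hence $Q_{y'}\cup Q_{y''}\subset\mathcal K'_y$.

By (d), there is an $\omega_{y'}$-open path $\pi'$ in $D$ from $Q_{y'}$ to $S$ that avoids $\mathcal K_{y'}$. By (4) it avoids the other two boxes, so it is open in all three configurations. Define $\pi''$ in the same way for $y''$. It starts in $Q_{y''}\subset\mathcal K_{y'}$, so it lies in $\mathcal K_{y'}$ and is disjoint from $\pi'$. These two paths contradict (c) for $y$.

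So there are at most $2(4r+5)^d$ candidates for each $H$ and $w$.

**Step 4: conclusion.** Sum over $w\in Q_x$ and $y$, and use finite energy to fill $Q_y$. Steps 2 and 3 give
$$\frac N2\,\mathbb P(x\text{ is an anchor with no extra arm})\le C\,\mathbb P(\mathcal G_x(s)),$$
where $C$ depends neither on $N$ nor on the radii. By (2), the expected number of such anchors is at most $\varepsilon T(s)/2$ when $N$ is large. ∎

## 6. Proof of Theorem 3

We prove (1). We will choose, in this order, a large integer $k_0$, a small $\varepsilon$, the radius $\rho$ of Lemma 9, and a large $\ell_0$. Let $\ell\ge\ell_0$ be an integer, and put
$$\ell_1=\Big\lfloor\frac{\ell}{15m+3}\Big\rfloor,\qquad n_k=\lceil2^{k/5}\rceil,\qquad s_0=2^{-k_0}\ell_1,\qquad n'=\lceil\sqrt{s_0}\,\rceil.$$

**Claim.** *The path of every seam of size at least $\ell$ meets one of the following sets:*

- *$\mathcal T(n_k,2^{-k}\ell_1)\cup\mathcal F(n_k,2^{-k}\ell_1)$, for some $k>k_0$;*
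- *$\mathcal T(n',s_0)$;*
- *the set of $(\rho,s_0)$-anchors.*

*Proof.* Let $(A,B,\gamma)$ be such a seam and let $\Sigma=\Sigma(A,B)$. Some coordinate takes $\ell$ consecutive values along $\gamma$. Among $5m+1$ disjoint blocks of $3\ell_1$ consecutive values, one contains no value taken on $\Sigma$. Choose a subpath $(x_t)$ on which the coordinate ranges exactly over the middle third of this block. It stays at distance greater than $\ell_1$ from $\Sigma$.

Select $\ell_1$ times at which the coordinate takes distinct values. The *weight* of a set of times is the number of selected times in it. An interval of weight at least $s$ gives a path of size at least $s$. Choose $a_t\in A\cap\Lambda_r(x_t)$ and $b_t\in B\cap\Lambda_r(x_t)$.

**Free pockets.** The weight of a pocket $Z$ of $B$ is that of $\{t:b_t\in Z\}$. Start with $\Sigma\cap B$ together with one arbitrary vertex of $B$. The pockets avoiding this set are nested or disjoint. So among those of weight greater than $\ell_1/100$, at most 100 are minimal. Add one vertex from each of these to obtain a set $R_B$, with $|R_B|\le5m+101$.

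Call a pocket of $B$ *free* if it avoids $R_B$. Free pockets have weight at most $\ell_1/100$, and distinct maximal free pockets are disjoint. Define $R_A$ and the free pockets of $A$ in the same way.

**Runs.** Say that there is a *$B$-break* after time $t$ if $b_t$ and $b_{t+1}$ do not lie in a common free pocket. In that case no edge of $B$ separates $\{b_t,b_{t+1}\}$ from $R_B$. So by Menger's theorem, $Q_{x_t}$ satisfies (C2) with $R=R_B$, provided it avoids $R_B$. Define $A$-breaks in the same way.

The breaks cut time into intervals, called *runs*. During a run with at least two times, $a_t$ stays in one maximal free pocket $X$ of $A$, and $b_t$ stays in one maximal free pocket $Z$ of $B$. These two pockets and the path of the run form a simple seam.

Let $\phi(k)\ell_1$ be the total weight of the runs of weight at least $2^{-k}\ell_1$. Since $\phi(k)=1$ for large $k$, there is a least $k\ge1$ with
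$$\phi(k)\ge\frac12-\frac1{4k}.$$
Put $s=2^{-k}\ell_1$, and call a run *long* if its weight is at least $s$. We need two facts.

1. *There are at least $2^k/(8k^2)$ long runs.* This is clear for $k=1$. For $k\ge2$, the runs with weight in $[s,2s)$ have total weight greater than $\ell_1/(4k^2)$.
2. *If $s>1$, there are three long runs with pairwise disjoint $A$-pockets and pairwise disjoint $B$-pockets.* Indeed, the long runs have total weight at least $\ell_1/4$, and choosing one run excludes runs of total weight at most $\ell_1/50$.

By fact 2, if $s>1$ and $Z$ is the $B$-pocket of a long run, then $(Z,B\setminus Z,A)$ is an $s$-triple. The same holds with $A$ and $B$ exchanged.

**Case 1: $k>k_0$.** By symmetry, we may assume that at least $2^k/(20k^2)$ long runs end with a $B$-break. Let $F_0$ be the set of their last vertices. For any subset of $F_0$, we can arrange (C1) by discarding a bounded number of vertices and then keeping a fixed fraction of the rest. Then (C2) holds too.

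If $s\le1$, then (C3) is automatic. So for large $k_0$, the set $F_0$ contains the vertex set of an $(n_k,s)$-comb, and it meets $\mathcal F(n_k,s)$.

Now let $s>1$. Write $X_x,Z_x$ for the pockets of the run ending at $x\in F_0$. The box $Q_x$ meets $X_x$, $Z_x$ and $B\setminus Z_x$. If $n_k$ of the pockets $Z_x$ coincide, then $F_0$ meets $\mathcal T(n_k,s)$ and we are done.

Otherwise there are at least $\sqrt{|F_0|/n_k}$ vertices for which the $Z_x$ are distinct and the $X_x$ are either all distinct or all equal. If they are all equal, replace $A$ by this common pocket. For large $k_0$, we can select from these vertices a set $F$ of size $n_k$ satisfying (C1) and (C2). It remains to check (C3).

Take a $J$-descendant, and let $O$ be the union of its chosen boxes. For all but at most $2qJ$ vertices $x\in F$, the set $O$ avoids $Z_x$, and in the distinct case it also avoids $X_x$. For such an $x$, fill $Q_x$ and put $O'=O\cup Q_x$. Then
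$$U_1=Z_x\cup Q_x,\qquad U_2=(B\setminus Z_x)\cup O',\qquad U_3=A\cup O'$$
all contain $x$ and form a $2m$-separated triple.

Since $n_k>2q(J+1)$, there is $x'\in F$ such that $O'$ avoids $Z_{x'}$, and in the distinct case also $X_{x'}$. The following pairs are the sides of seams of size at least $s$:

- in the distinct case, $(X_x\cup Q_x,U_1)$ and $(X_{x'},Z_{x'})$;
- in the equal case, $(U_3,U_1)$ and $(U_3,Z_{x'})$, since then $|\partial U_3|\le m$.

So each $U_i$ contains an $s$-side. This proves (C3), and $F$ meets $\mathcal F(n_k,s)$.

**Case 2: $k\le k_0$.** Now $s\ge s_0$, and $s_0$ is large when $\ell_0$ is. Take the three runs of fact 2, and let $\Phi$ be the union of the four pockets of the first two. Call $t$ *blocked* if $Q_{x_t}$ meets $\Phi$.

Suppose the third run contains at least $4n'$ blocked times. Then $n'$ of their boxes meet the same pocket. Their centres are contacts of the $s_0$-triple defined by that pocket, so $\gamma$ meets $\mathcal T(n',s_0)$.

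Otherwise there is an interval of unblocked times with weight at least $(s_0-4n')/(4n')>2\rho+1$. Extend it to a maximal unblocked interval. The times of the first run are blocked, so this interval is adjacent to a blocked time. Let $x$ be the vertex at that time.

The path of the interval cannot lie inside $\Lambda_\rho(x)$, and $\ell_1\ge\rho$. So $x$ is a $(\rho,s_0)$-anchor, after exchanging $A$ with $B$, exchanging the first two runs, or reversing time if necessary. ∎

The $r$-neighbourhood of the union of the sets in the Claim meets every $\ell$-side. Since $n_k^{-J}\le2^{-k(K+1)}$, Lemmas 7, 8 and 9 give
$$T(\ell)\le C\sum_{k>k_0}2^{-k(K+1)}\,T(2^{-k}\ell_1)+C\big(s_0^{-1/2}+\varepsilon\big)T(s_0),$$
where $C$ does not depend on $k_0$ or $\varepsilon$.

Let $\Theta=\sup_{s>0}s^KT(s)$. Since $T(s)=T(\lceil s\rceil)$ and $T(s)=0$ for large $s$, the supremum is finite and is attained at an integer. For integers $\ell\ge\ell_0$ we obtain
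$$\ell^KT(\ell)\le C\Big[2^{-k_0}+2^{k_0K}\big(s_0^{-1/2}+\varepsilon\big)\Big]\Theta.$$
Choose $k_0$, then $\varepsilon$, then $\ell_0$, so that the right side is at most $\Theta/2$. None of these choices depends on $V$. As $T\le|V|$, it follows that $\Theta\le\ell_0^K|V|$. This proves (1) and Theorem 3. ∎

## 7. Points where large clusters meet do not percolate

We return to $\mathbb Z^d$, still at $p_c$. Fix $r\geq 1$. Call $x$ *$L$-split* if two distinct clusters in $\Lambda_{2L}(x)$ each meet both $\Lambda_r(x)$ and $S_{2L}(x)$. Along a path of split points the two clusters may change, so Theorem 3 does not apply directly.

**Proposition 10.** *For every $\varepsilon>0$ there are arbitrarily large $L$ such that, with probability at least $1-\varepsilon$, no $*$-path of $L$-split points joins $\Lambda_L$ to $S_{2L}$.*

*Proof.* We first find scales with few crossing clusters. Fix an integer $\kappa\ge2/\alpha$, with $\alpha$ as in (P2). Put $\ell_i=2^{2^i}$ and $L_i=\ell_i^\kappa$, so that $\ell_{i+1}\le L_i^\alpha$.

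By (P2) and the Borel–Cantelli lemma, almost surely for all large $i$ at most one cluster in $\Lambda_{L_i}$ meets both $\Lambda_{\ell_{i+1}}$ and $S_{L_i}$. If also $\Lambda_{\ell_i}\leftrightarrow S_{L_i}$ for all large $i$, then successive crossings are joined to each other and form an infinite cluster. This contradicts (P1). By Borel–Cantelli again, for infinitely many $i$,
$$\mathbb P(\Lambda_{\ell_i}\leftrightarrow S_{L_i})\le1-i^{-2}.\tag{5}$$

Take such an $i$, large, and write $\ell=\ell_i$, $L=L_i$ and $V=\Lambda_L$. Call a cluster in $V$ *crossing* if it meets both $\Lambda_\ell$ and $S_L$. Consider three events:

1. there are at least $\ell^{1/20}$ crossing clusters;
2. some three distinct clusters in $V$ have at least $\ell^{1/4}$ contacts;
3. there is a seam in $V$ of size at least $\ell^{1/2}$.

By (5) and (P3), the first has probability at most $(1-i^{-2})^{\ell^{1/20}}$. The second is bounded by Lemma 7 with $s=1$, and the third by (1). Taking $K$ large in terms of $\kappa$ and $d$, all three have probability $O(L^{-d-1})$.

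Suppose none of them occurs, but there is a $*$-path of split points from $0$ to $S_{\ell/2}$. Stop the path at its first visit to $S_{\ell/2}$. For each of its vertices $x$ we have $V\subset\Lambda_{2L}(x)$, so $\Lambda_r(x)$ meets two distinct crossing clusters.

At most $\ell^{3/20}\ell^{1/4}=\ell^{2/5}$ vertices $x$ have $Q_x$ meeting three crossing clusters. So some subpath of diameter at least $\ell^{1/2}$ contains no such vertex. For consecutive vertices $x,x'$ of this subpath, $\Lambda_r(x)\cup\Lambda_r(x')\subset Q_x$. The pair of crossing clusters is therefore the same all along it. This gives a seam of size at least $\ell^{1/2}$, a contradiction.

A union bound over the starting point in $\Lambda_L$ finishes the proof. ∎

## 8. Proofs of Theorems 1 and 2

Call a random set $\mathcal U\subset\mathbb Z^d$ *sparse* if there are $c,C>0$ such that, for all $x$ and $n$, the probability that $x$ lies in a $*$-connected component of $\mathcal U$ of diameter at least $n$ is at most $Ce^{-cn}$. By the Peierls argument, a site process with a fixed finite range of dependence is sparse when its marginals are small enough.

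**Proposition 11.** *For all $d\ge2$ and $r\ge1$ there is $p>p_c$ such that the set of vertices within distance $r-1$ of $\mathcal C_p$ is covered by two sparse sets.*

*Proof.* Let $L$ be given by Proposition 10 for a small $\varepsilon$. Let $\mathcal U$ be the set of $x$ such that either $x$ is $L$-split in $\omega_{p_c}$, or some edge in $\Lambda_{2L}(x)$ has its label in $[p_c-\delta,p_c+\delta]$.

Call $z\in\mathbb Z^d$ *bad* if a $*$-path in $\mathcal U$ joins $\Lambda_L(Lz)$ to $S_{2L}(Lz)$. This event depends only on the labels in $\Lambda_{4L}(Lz)$. Its probability is at most $2\varepsilon$ if $\delta=\delta(L)>0$ is small. So the set of bad sites is sparse when $\varepsilon$ is small, depending only on $d$. If $x$ lies on a $*$-path in $\mathcal U$ of diameter greater than $4L$, then $\lfloor x/L\rfloor$ is bad. Hence $\mathcal U$ is sparse.

Put $p=p_c+\delta$, and let $\mathcal U'$ be the set of $x\notin\mathcal U$ within distance $r-1$ of $\mathcal C_p$. For $x\in\mathcal U'$, choose $v(x)\in\mathcal C_p\cap\Lambda_{r-1}(x)$.

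Let $x,x'\in\mathcal U'$ be at distance 1. Both $v(x)$ and $v(x')$ lie in $\Lambda_r(x)$ and are connected to $S_{2L}(x)$ in $\omega_p$. In $\Lambda_{2L}(x)$ the configurations $\omega_{p_c-\delta}$, $\omega_{p_c}$ and $\omega_p$ agree, and $x$ is not split. So $v(x)\leftrightarrow v(x')$ in $\omega_{p_c-\delta}$.

Each $*$-connected component of $\mathcal U'$ therefore lies within distance $r$ of a single cluster of $\omega_{p_c-\delta}$. By subcritical exponential decay, $\mathcal U'$ is sparse. ∎

**Lemma 12.** *Let $2\le k\le d$, and let $\mathcal U_2,\dots,\mathcal U_k$ be sparse. Almost surely there is an infinite $*$-path avoiding all of them.*

*Proof.* By Borel–Cantelli, almost surely there is $n_0\ge16$ with the following property. If $|y|\ge n_0$, then any $*$-connected component of any $\mathcal U_i$ that contains $y$ has diameter less than $|y|/8$.

Work in $\mathbb Z^k\subset\mathbb Z^d$. For $n>n_0$, colour the cube $[n_0,n_0+2n]\times[-n,n]^{k-1}$ as follows.

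- If $|x_i|>x_1/4$ for some $i\ge2$, give $x$ the least such $i$ as its colour.
- Otherwise give $x$ the least colour $i$ with $x\in\mathcal U_i$, or colour 1 if there is none.

Suppose a $*$-path of colour $i\ge2$ goes from $\{x_i=-n\}$ to $\{x_i=n\}$. Consider the part strictly between its last visit to $\{x_i<-x_1/4\}$ and its next visit to $\{x_i>x_1/4\}$. This part was coloured by the second rule, so it lies in $\mathcal U_i$. Its first vertex $y$ has $|y|=y_1\geq n_0$ and $y_i<-y_1/4+2$. Its last vertex has positive $i$th coordinate. So its diameter is at least $|y|/8$, which is impossible.

By (P5), a $*$-path of colour 1 joins $\{x_1=n_0\}$ to $\{x_1=n_0+2n\}$. Its starting point lies in a finite set that does not depend on $n$. König's lemma gives the infinite path. ∎

**Proof of Theorem 1.** Take $h$ to be an integer. Apply Proposition 11 with $r=h+2$, and Lemma 12 with $k=3$. We get an infinite $*$-path at distance greater than $h+1$ from $\mathcal C_p$. Join consecutive vertices by shortest nearest-neighbour paths. The added vertices are within distance 1 of the $*$-path, so we obtain an infinite connected set at distance greater than $h$ from $\mathcal C_p$. ∎

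**Proof of Theorem 2.** For an integer $n$, call $z\in\mathbb Z^d$ *good* if, in $\omega_{p'}$:

- $\Lambda_n(nz)\leftrightarrow S_{8n}(nz)$; and
- exactly one cluster in $\Lambda_{6n}(nz)$ meets both $\Lambda_{2n}(nz)$ and $S_{6n}(nz)$.

Since $p'>p_c$, the probability of this tends to 1 as $n\to\infty$ [Gr, Section 7.4]. Fix $n$ so large that $\{x:\lfloor x/n\rfloor\text{ is not good}\}$ is sparse.

Apply Proposition 11 with $r=10n$, and Lemma 12 with $k=4$. We get $p>p_c$ and an infinite $*$-path at distance at least $10n$ from $\mathcal C_p$, along which every $\lfloor x/n\rfloor$ is good. If $z,z'$ are good and at distance 1, their open crossings are joined inside $\Lambda_{6n}(nz)$. So $\omega_{p'}$ contains an infinite path within distance $9n$ of the $*$-path, and this path avoids $\mathcal C_p$. ∎
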